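\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddt}{\frac{\dd}{\dd t}}
\newcommand{\pn}{\phi_{\neq}}
\newcommand{\pz}{\phi_{=}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

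\begin{document}

\title[Kuramoto-Sivashinsky with noise and with shear]{Global existence for the Kuramoto-Sivashinsky equation with white noise in two dimensions and with a shear flow in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Kuramoto-Sivashinsky equation on the two-dimensional torus, driven by space-time white noise and advected by a given flow. We prove that the renormalized equation is globally well posed in $L^2$ for all periods, flows and data, with bounds that do not depend on the data. The front speed and the energy density are bounded independently of the periods, and stationary solutions exist on the whole plane. In three dimensions, we prove global existence for large data on any torus in the presence of a strong shear flow. The proofs use a one-sided estimate that takes the place of the maximum principle.
\end{abstract}

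\keywords{Kuramoto-Sivashinsky, space-time white noise, shear flow, global existence, Oleinik inequality, enhanced dissipation}
\subjclass[2020]{35K25, 35K58, 60H15, 76F25}

\maketitle

\section{Introduction}\label{s:intro}

This article concerns global existence for the Kuramoto-Sivashinsky equation (KSE)
\begin{equation}\label{eq:KSE}
\pa_t\phi+\tfrac12|\nabla\phi|^2+\Delta^2\phi+\Delta\phi=0
\end{equation}
when it is forced by noise or advected by a flow. The KSE describes unstable flame fronts and phase turbulence \cite{Siv,KT}. We pose it on a torus $\T^d$ with arbitrary periods $L_1,\dots,L_d$, so that any number of modes may grow in each direction. We write $\bar f$ for the spatial mean of $f$ and set $\tilde f=f-\bar f$.

Our first object is the two-dimensional equation
\begin{equation}\label{eq:SKSE}
\pa_t\phi+\bv\cdot\nabla\phi+\tfrac12|\nabla\phi|^2+\Delta^2\phi+\Delta\phi=\sigma\xi,
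\end{equation}
where $\bv$ is a smooth, steady, divergence-free field, $\sigma\geq0$, and $\xi$ is space-time white noise. For $\bv=0$ this is the standard model of a surface eroded by ions \cite{CB}. Its large scales are expected to follow the KPZ equation \cite{Yak}.

When $\sigma>0$, the gradient of the solution is not a function, and \eqref{eq:SKSE} must be renormalized. Fix a smooth $\theta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and let
\[
Y(t)=\sigma\int_{-\infty}^t\theta(t-s)\,\e^{-(t-s)\Delta^2}\xi(\dd s).
\]
Let $\xi_\eps$ and $Y_\eps$ be spatial mollifications of $\xi$ and $Y$ at scale $\eps$. We consider
\begin{equation}\label{eq:reg}
\pa_t\phi_\eps+\bv\cdot\nabla\phi_\eps+\tfrac12\big(|\nabla\phi_\eps|^2-c_\eps\big)+\Delta^2\phi_\eps+\Delta\phi_\eps=\sigma\xi_\eps,
\qquad c_\eps=\E|\nabla Y_\eps|^2 .
\end{equation}
The constant $c_\eps$ diverges logarithmically. It only translates the front and does not affect $\nabla\phi_\eps$.

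In one dimension the nonlinearity conserves $\|\pa_x\phi\|_{L^2}$. This fact underlies both the deterministic theory \cite{Otto,GJO} and the stochastic one \cite{DE,Fer}. In two dimensions it is false, and there is no maximum principle. Global solutions of \eqref{eq:KSE} have been obtained on thin domains \cite{ST,BKRZ} and for small data with at most one growing mode in each direction \cite{AM19,AM21}; see \cite{AMM,TM} for recent accounts. Large data can be treated after adding a strong mixing flow \cite{FM}, and strong transport noise delays blow-up with high probability \cite{FGL}. Coti Zelati, Dolce, Feng and Mazzucato \cite{CZDFM} showed that a strong shear flow suffices, if no mode grows across the flow. We know of no global result for \eqref{eq:SKSE} with $\sigma>0$.

Our main result is that \eqref{eq:SKSE} is globally well posed and comes down from infinity. We use the energy space $\cX_T=C([0,T];L^2)\cap L^2(0,T;H^2)$.

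\begin{theorem}\label{t:main}
Let $L_1,L_2>0$, $\sigma\geq0$ and $\bv$ be arbitrary. For every $\phi_0\in L^2(\T^2)$, equation \eqref{eq:reg} has a unique solution with data $\phi_0$ that belongs to $\cX_T$ for all $T<\infty$. As $\eps\to0$, it converges in probability in $C([0,T];L^2)$ to a limit $\phi$ that does not depend on the mollifier. For every $q<\infty$,
\begin{equation}\label{eq:cdfi}
\sup_{t>0}\ \E\sup_{\phi_0\in L^2}\Big(\min\{t,1\}^{5/3}\,\|\tilde\phi(t)\|_{L^2}\Big)^q<\infty .
\end{equation}
The process $\tilde\phi$ is Markov and Feller, and it has an invariant probability measure.
\end{theorem}

We call $\phi$ the solution of \eqref{eq:SKSE}. The case $\sigma=0$ is allowed, so the conclusion of \cite{CZDFM} holds with no condition on the periods, the profile or the amplitude.

The constant in \eqref{eq:cdfi} depends on the torus. Since the noise is unbounded on large domains, a different argument is needed to control the thermodynamic limit.

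\begin{theorem}\label{t:uniform}
Let $L_1,L_2\geq1$. There is a constant $C$, depending only on $\sigma$ and $\|\bv\|_{L^\infty}$, and a time $T_0$, which may also depend on the periods, such that for all $\phi_0\in L^2(\T^2)$ and $T\geq T_0$,
\[
\frac{\big|\E[\bar\phi(T)-\bar\phi(1)]\big|}{T-1}+\frac1{T-1}\int_1^T\E\,\overline{|\nabla(\phi-Y)|^2}\,\dd t\leq C .
\]
\end{theorem}

\begin{corollary}\label{c:plane}
Let $\bv=0$. On a suitable probability space there are a white noise $\xi$ on $\R\times\R^2$ and a solution $\phi$ of \eqref{eq:SKSE} on $\R\times\R^2$ such that $(\nabla\phi,\xi)$ is stationary in space and time and $\E|\nabla(\phi-Y)|^2<\infty$. For each $t$, the noise after time $t$ is independent of $(\nabla\phi,\xi)$ before time $t$.
\end{corollary}

On the plane, a solution means that $\vp=(\phi-Y)/4\in L^2_{loc}(\R;H^2_{loc})$ solves equation \eqref{eq:P} below.

Our second object is the three-dimensional KSE with a shear flow of amplitude $A$,
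\begin{equation}\label{eq:3D}
\pa_t\phi+A\,U(y)\pa_x\phi+\tfrac12|\nabla\phi|^2+\Delta^2\phi+\Delta\phi=0,\qquad (x,y)\in\T^1\times\T^2 .
\end{equation}
Feng, Shi and Wang \cite{FSW} pointed out that the method of \cite{CZDFM} does not apply to \eqref{eq:3D}, because the average in $x$ solves a forced two-dimensional KSE. They used helical flows instead, with one period smaller than $2\pi$; see \cite{KW} for the Couette flow. We let $\pz$ be the average of $\phi$ in $x$, and $\pn=\phi-\pz$.

\begin{theorem}\label{t:3D}
Let $L_1,L_2,L_3>0$, and let $U\in C^\infty(\T^2)$ have level sets of measure zero. For every $R>0$ there is $A_0$ such that, if $A\geq A_0$ and $\|\phi_0\|_{L^2}\leq R$, then \eqref{eq:3D} has a unique solution with data $\phi_0$ that belongs to $\cX_T$ for all $T<\infty$. It satisfies $\|\pn(t)\|_{L^2}\leq18\,\e^{-t}\|\pn(0)\|_{L^2}$ for $t\geq0$. For $t\geq1$, the norm $\|\tilde\phi(t)\|_{L^2}$ is bounded by a constant that depends only on the periods.
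\end{theorem}

We do not settle the three-dimensional problem without a flow (see Remark \ref{r:dim}). Nor do we prove uniqueness of the invariant measure, or of solutions on the plane.

All of these results come from one estimate. Following Da Prato and Debussche \cite{DD}, we write $\phi=Y+4\vp$. The remainder solves
\begin{equation}\label{eq:P}
\pa_t\vp+2|\nabla\vp|^2+\Delta^2\vp+\Delta\vp+(\bv+\nabla Y)\cdot\nabla\vp=(1-\Delta)F
\end{equation}
with continuous $Y$ and $F$. Here $\nabla Y\cdot\nabla\vp$ stands for $\dv(Y\nabla\vp)-Y\Delta\vp$. For the inviscid Hamilton-Jacobi equation, the maxima of $\Delta\vp$ and of $-\vp$ do not increase. The bi-Laplacian destroys this property, but a penalized maximum survives. For $V\in C^\infty(\T^2)$, set
\begin{equation}\label{eq:Lambda}
\Lambda[V]=\sup\Big\{\int\rho V-\frac12\int\frac{(\Delta\rho)^2}{\rho}\ :\ \rho\in C^\infty(\T^2),\ \rho>0,\ \int\rho=1\Big\}.
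\end{equation}
The supremum is attained, by Lemma \ref{l:max}.

\begin{proposition}\label{p:key}
Let $Y$, $F$ and $\chi$ be smooth functions of $(t,x)$, and let $\vp$ be a smooth solution of \eqref{eq:P} on $\T^2$. Set $\Lambda(t)=\Lambda[\Delta\vp-\vp-\chi]$, and let $\rho=\rho(t)$ be the maximizer. Then $\Lambda$ is locally Lipschitz and, for a.e.\ $t$,
\begin{equation}\label{eq:key}
\frac{\dd\Lambda}{\dd t}+c_0\mathcal D\leq\int\rho\,\Big(C_0\big(1+|\bv|+|Y|+|F|+|\nabla\chi|\big)^8-\pa_t\chi\Big),
\end{equation}
where $\mathcal D=\int\rho\,\big(1+(\Lambda+\vp+\chi)^2+|\nabla\log\rho|^8\big)$ and $c_0,C_0>0$ are absolute constants.
\end{proposition}

The coefficients enter \eqref{eq:key} pointwise and without derivatives, and the comparison function $\chi$ is free. Taking $\chi=-\bar\vp$ gives Theorem \ref{t:main}. Taking for $\chi$ a random Lipschitz function that grows fast wherever the noise is large gives Theorem \ref{t:uniform}. Theorem \ref{t:3D} combines the bound \eqref{eq:cdfi} for $\sigma=0$ with enhanced dissipation, in a bootstrap modeled on \cite{BH,CZDFM}.

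Proposition \ref{p:key} is a fourth-order analogue of Oleinik's inequality \cite{Ole}. The role of $\Delta\phi$ in the regularity of the KSE was stressed in \cite{LM}, and the large scales of the one-dimensional KSE were compared with Burgers' equation in \cite{Otto,GJO}. The functional \eqref{eq:Lambda} is modeled on the variational formula for a principal eigenvalue \cite{DV}, and we use $\rho$ much as in Evans' adjoint method \cite{Eva}. Bounds of the form \eqref{eq:cdfi} are familiar from \cite{MW}, where they come from a damping nonlinearity.

Below, $\|\cdot\|$ is the $L^2$ norm. Unless stated otherwise, the constants $c$ and $C$ may depend on the periods.

Section \ref{s:noise} derives Theorems \ref{t:main} and \ref{t:uniform} and Corollary \ref{c:plane} from Proposition \ref{p:key}. Section \ref{s:shear} proves Theorem \ref{t:3D}. Section \ref{s:onesided}, which is independent of the other two, proves the proposition.

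\section{Global existence for the KSE with white noise}\label{s:noise}

\subsection{Splitting of the solution and proof of Theorem \ref{t:main}}

Let $Y'$ be defined as $Y$, with $\theta'$ in place of $\theta$. Then $(\pa_t+\Delta^2)Y=\sigma\xi+Y'$. Hence $\phi_\eps=Y_\eps+4\vp_\eps$ solves \eqref{eq:reg} if and only if $\vp_\eps$ solves \eqref{eq:P} with coefficients $Y_\eps$ and
\[
F_\eps=-\tfrac14(1-\Delta)^{-1}\Big(\tfrac12Z_\eps+Y'_\eps+\Delta Y_\eps+\dv(\bv Y_\eps)\Big),\qquad Z_\eps=|\nabla Y_\eps|^2-c_\eps .
\]

\begin{lemma}\label{l:noise}
As $\eps\to0$, $(Y_\eps,F_\eps)$ converges in $C([0,T];(C^0\cap H^{3/4})\times C^0)$, with all moments, to a limit $(Y,F)$ that does not depend on the mollifier. The limit is stationary in time, and its restriction to $[n,n+1]$ depends only on the noise in $[n-1,n+1]$. If $L_1,L_2\geq1$, then on every unit space-time cube $\mathcal Q$ the convergence in the supremum norm is uniform in the periods, and
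\begin{equation}\label{eq:moments}
\E\sup_{\mathcal Q}(|Y|+|F|)^q\leq C(q,\sigma,\|\bv\|_{L^\infty})\qquad\text{for all }q<\infty .
\end{equation}
\end{lemma}

\begin{proof}
In the orthonormal Fourier basis, the $k$th coefficient of $Y$ has covariance
\[
a_k(\tau)=\sigma^2\int_0^\infty\theta(s)\theta(s+|\tau|)\,\e^{-(2s+|\tau|)|k|^4}\dd s
\]
at time lag $\tau$. With $\delta=1/16$,
\begin{equation}\label{eq:spec}
|a_k(\tau)|\leq C(1+|k|)^{-4},\qquad|a_k(0)-a_k(\tau)|\leq C|\tau|^\delta(1+|k|)^{-4+4\delta}.
\end{equation}
The same bounds hold for $Y'$. By Wick's formula, the $k$th coefficient of $Z_\eps$ has covariance
\[
\frac{2}{L_1L_2}\sum_{l+m=k}(l\cdot m)^2a_l(\tau)a_m(\tau),
\]
with the symbols of the mollifier inserted. For $s>2$, the sums $(L_1L_2)^{-1}\sum_k(1+|k|)^{-s}$ are bounded, uniformly in $L_1,L_2\geq1$. So this covariance is bounded and $\delta$-H\"older in $\tau$, uniformly in $k$, and $(1-\Delta)^{-1}Z_\eps$ satisfies \eqref{eq:spec} as well. The difference between two mollifications at scales at most $\eps$ gains a factor $\eps^\delta$, at the cost of $\delta$ more powers of the frequencies.

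All these fields lie in the first two Wiener chaoses. Hypercontractivity and Kolmogorov's criterion give the convergence and the moment bounds for $Y$, $Y'$ and $(1-\Delta)^{-1}Z_\eps$, as well as the convergence of $Y_\eps$ in $C([0,T];H^{3/4})$. The operators $(1-\Delta)^{-1}$ and $(1-\Delta)^{-1}\dv$ are convolutions with kernels in $L^1(\R^2)$, so Minkowski's inequality handles the remaining terms of $F_\eps$. The range of dependence follows from the support of $\theta$.
\end{proof}

We now treat \eqref{eq:P} pathwise. Set
\[
M=1+\|\bv\|_{L^\infty}+\sup_{0\le t\le T}\big(\|Y\|_{L^\infty}+\|Y\|_{H^{3/4}}+\|F\|_{L^\infty}\big),\qquad N(t)=\|\tilde\vp(t)\| .
\]
If $\vp\in\cX_T$ is a solution, every term of \eqref{eq:P} lies in $L^2(0,T;H^{-2})$, which justifies the energy estimates below. We use the Gagliardo-Nirenberg inequalities
\begin{equation}\label{eq:GN}
\|f\|_{L^4}\leq C\|f\|^{1-\frac d8}\|f\|_{H^2}^{\frac d8},\qquad\|\nabla f\|_{L^4}\leq C\|\tilde f\|^{\frac12-\frac d8}\|\Delta f\|^{\frac12+\frac d8},\qquad d=2,3 .
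\end{equation}
Testing \eqref{eq:P} with $\tilde\vp$ and with $1$ gives
\begin{gather}
\ddt N^2+\|\Delta\vp\|^2\leq CM^2(1+N^2)^3,\label{eq:energy}\\
\ddt\bar\vp=-2\,\overline{|\nabla\vp|^2}+\overline{Y\Delta\vp}+\bar F.\label{eq:mean}
\end{gather}
Next, let $w=\vp_1-\vp_2$ be the difference of two solutions with coefficients $(Y_i,F_i)$ bounded by $M$. Since $\int w\,\nabla(\vp_1+\vp_2)\cdot\nabla w=-\frac12\int w^2\Delta(\vp_1+\vp_2)$, the first inequality in \eqref{eq:GN} gives
\begin{multline}\label{eq:stab}
\ddt\|w\|^2+\|\Delta w\|^2\leq C\big(M^2+\|\Delta\vp_1\|^2+\|\Delta\vp_2\|^2\big)\|w\|^2\\
+C\|Y_1-Y_2\|_{L^\infty}^2\|\Delta\vp_2\|^2+C\|F_1-F_2\|_{L^\infty}^2 .
\end{multline}

\begin{proposition}\label{p:path}
Let $Y\in C([0,T];C^0\cap H^{3/4})$ and $F\in C([0,T];C^0)$. For every $\vp_0\in L^2(\T^2)$, equation \eqref{eq:P} has a unique solution $\vp\in\cX_T$. Its norm in $\cX_T$ is bounded in terms of $M$, $T$ and $\|\vp_0\|$, it is a locally Lipschitz function of $(\vp_0,Y,F)$, and
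\begin{equation}\label{eq:univ}
\|\tilde\vp(t)\|\leq C\big(M^7+t^{-5/3}\big),\qquad0<t\leq T .
\end{equation}
\end{proposition}

\begin{proof}
Assume first that $\vp_0$, $Y$ and $F$ are smooth. A smooth solution then exists for a short time. It persists as long as $N$ is bounded. Indeed, \eqref{eq:energy} and \eqref{eq:mean} then bound $\vp$ in the energy space, and the inequality $\||\nabla\vp|^2\|_{H^{k-2}}\leq C\|\vp\|_{H^2}\|\vp\|_{H^k}$ closes the $H^k$ estimate for every $k\geq2$.

We apply Proposition \ref{p:key} with $\chi=-\bar\vp$, so that $\Lambda=\Lambda[\Delta\vp-\tilde\vp]$. Choosing a constant density in \eqref{eq:Lambda} shows that $\Lambda\geq0$. By Lemma \ref{l:max},
\begin{equation}\label{eq:NLambda}
N\leq C(1+\Lambda).
\end{equation}
The embedding $W^{1,1}(\T^2)\subset L^2(\T^2)$ gives $\|\rho\|\leq C(1+\int\rho|\nabla\log\rho|)\leq C\mathcal D^{1/8}$. Hence, by Poincar\'e's inequality,
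\begin{equation}\label{eq:LambdaD}
\Lambda=\int\rho(\Lambda+\tilde\vp)-\int\rho\tilde\vp\leq\mathcal D^{1/2}+C\mathcal D^{1/8}\|\nabla\vp\|\leq C\big(\mathcal D+\|\nabla\vp\|^2\big)^{5/8}.
\end{equation}
By interpolation,
\[
\big|\overline{Y\Delta\vp}\big|\leq CM\|\nabla\vp\|^{3/4}\|\Delta\vp\|^{1/4}\leq\overline{|\nabla\vp|^2}+CM^{8/5}\|\Delta\vp\|^{2/5}.
\]
Put $n=(1+N^2)^{1/2}$. Then \eqref{eq:key}, \eqref{eq:mean} and Young's inequality give
\[
\frac{\dd\Lambda}{\dd t}+c\big(\mathcal D+\|\nabla\vp\|^2\big)\leq CM^8+CM^2n^{5/4}+n^{-5}\|\Delta\vp\|^2 .
\]
The last term is absorbed with the help of \eqref{eq:energy}, which yields
\[
\ddt\big(-n^{-3}\big)\leq-\tfrac32n^{-5}\|\Delta\vp\|^2+CM^2n .
\]
Let $\mathcal L=\Lambda+2-n^{-3}$, so that $\Lambda+1\leq\mathcal L\leq\Lambda+2$. Adding the last two inequalities and using \eqref{eq:NLambda}, \eqref{eq:LambdaD} and $\mathcal D\ge1$, we find
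\[
\frac{\dd\mathcal L}{\dd t}\leq-c\mathcal L^{8/5}+CM^8+CM^2\mathcal L^{5/4}\leq-\tfrac c2\mathcal L^{8/5}+CM^{10}.
\]
Therefore, whatever the initial data,
\begin{equation}\label{eq:univLambda}
\Lambda[\Delta\vp(t)-\tilde\vp(t)]\leq C\big(M^7+t^{-5/3}\big).
\end{equation}
By \eqref{eq:NLambda}, the solution is global and satisfies \eqref{eq:univ}.

Estimate \eqref{eq:energy} bounds $N$ on a short initial interval, and \eqref{eq:univ} bounds it afterwards. With \eqref{eq:energy} and \eqref{eq:mean}, this bounds $\vp$ in $\cX_T$ in terms of $M$, $T$ and $\|\vp_0\|$. For general data and coefficients, we mollify them. By \eqref{eq:stab} the smooth solutions form a Cauchy sequence in $\cX_T$. The same estimate gives uniqueness and Lipschitz dependence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\vp$ solve \eqref{eq:P} with the coefficients of Lemma \ref{l:noise} and data $(\phi_0-Y(0))/4$, and set $\phi=Y+4\vp$. Lemma \ref{l:noise} and Proposition \ref{p:path} give the existence and uniqueness of $\phi_\eps$ and its convergence to $\phi$, uniformly for $\phi_0$ in bounded sets. Applying \eqref{eq:univ} on $[\max\{t-1,0\},t]$ and using stationarity gives \eqref{eq:cdfi}.

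The solution maps of \eqref{eq:reg} from time $s$ to time $t$ form a flow, commute with the addition of constants, and depend only on the noise in $[s,t]$. These properties pass to the limit, and the limiting maps are continuous. Hence $\tilde\phi$ is Markov and Feller. Finally, \eqref{eq:energy} and \eqref{eq:univ} give
\begin{equation}\label{eq:H2}
\sup_{t\geq1}\E\int_t^{t+1}\|\Delta\vp\|^2\,\dd s<\infty .
\end{equation}
So the time averages of $\E\|\tilde\phi\|_{H^{3/4}}$ over $[1,T]$ are bounded, and the Krylov-Bogoliubov theorem provides an invariant measure.
\end{proof}

\subsection{Estimates uniform in the periods}

In this subsection $L_1,L_2\geq1$. Constants $C$ do not depend on the periods, while constants $C_L$ may. We first build the comparison function. The next lemma is a variant of the linear bound for greedy lattice animals \cite{CGGK} that needs no independence in space.

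\begin{lemma}\label{l:chi}
Let $K_n\geq0$, $n\geq1$, be random continuous functions on $\T^2$. Assume that those with indices of the same parity are independent, and that $\E\sup_QK_n^6\leq C$ for every unit square $Q$. Then there are random $1$-Lipschitz functions $\chi_n$ such that
\[
\chi_1=0,\qquad\chi_{n+1}\geq\chi_n+K_n,\qquad\sup_x\E\chi_n(x)\leq Cn .
\]
\end{lemma}

\begin{proof}
Partition $\T^2$ into rectangles with sides in $[1/2,1]$. Fix a parity and an integer $j\geq0$, and let $k=2^{j+2}$. If $n$ has the chosen parity, let $\mathcal B_n$ be the set of centers of the rectangles on which $\sup K_n>2^j$. Otherwise let $\mathcal B_n=\emptyset$. Define $\zeta_1=0$ and
\[
\zeta_{n+1}(x)=\max\Big\{\zeta_n(x),\ \max_{z\in\mathcal B_n}\big(\zeta_n(z)+k-k^{-1}\operatorname{dist}(x,z)\big)\Big\}.
\]
Each $\zeta_n$ is $k^{-1}$-Lipschitz. On a rectangle whose center lies in $\mathcal B_n$, we have $\zeta_{n+1}-\zeta_n\geq k-2/k\geq2^{j+1}$.

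The set $\mathcal B_n$ is independent of $\zeta_n$, and it contains a given center with probability at most $Ck^{-6}$. Also $\sum_z\e^{-\operatorname{dist}(x,z)/k^2}\leq Ck^4$, the sum being over all centers. Bounding the maximum of the exponentials by their sum, we get
\[
\sup_x\E\,\e^{\zeta_{n+1}(x)/k}\leq(1+Ck^{-2})\sup_x\E\,\e^{\zeta_n(x)/k}.
\]
By Jensen's inequality, $\E\zeta_n(x)\leq Cn/k$.

Let $\chi_n$ be $n-1$ plus the sum of the $\zeta_n$ over both parities and all $j$. Its Lipschitz constant is at most $2\sum_j2^{-j-2}=1$, and its expectation is at most $Cn$. Its increment at $x$ is at least $1$, and at least $2^{j+1}$ whenever $K_n(x)>2^j$. So the increment is at least $K_n(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:uniform}]
\emph{Step 1: the front speed is bounded above.} By Lemma \ref{l:noise}, Lemma \ref{l:chi} applies to
\[
K_n(x)=1+C_0\sup_{n\leq t\leq n+1}\big(2+|\bv|+|Y|+|F|\big)^8(t,x).
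\]
Let $\chi(t,x)$ be the linear interpolation in time of the $\chi_n$. Then $|\nabla\chi|\leq1$, and $\pa_t\chi\geq K_n$ on $(n,n+1)$.

Fix a realization and $T\ge2$. Mollify $\chi$ in space, and replace $\vp$, $Y$ and $F$ by the smooth approximations from the proof of Proposition \ref{p:path}. If the approximations are close enough, the right-hand side of \eqref{eq:key} is nonpositive on $[1,T]$. Since $\Lambda[V]\geq\bar V$ and $\chi(1)=0$, we obtain from \eqref{eq:univLambda}
\[
-\bar\vp(T)-\bar\chi(T)\leq\Lambda(T)\leq\Lambda(1)=\Lambda[\Delta\vp(1)-\tilde\vp(1)]-\bar\vp(1)\leq C_LM^7-\bar\vp(1),
\]
where $M$ refers to the interval $[0,1]$. The inequality between the two extremes passes to the limit. Taking expectations,
\begin{equation}\label{eq:speed}
\E[\bar\vp(1)-\bar\vp(T)]\leq CT+C_L .
\end{equation}

\emph{Step 2: the energy density.} Let $\tn{f}_q^q=(T-1)^{-1}\int_1^T\E\,\overline{|f|^q}\,\dd t$. Let $P_j$, $j\geq0$, be smooth Littlewood-Paley projections, with $P_0$ localizing to $|k|\leq2$ and $P_j$ to $2^{j-1}\leq|k|\leq2^{j+1}$. Their kernels are bounded in $L^1$, uniformly in the periods. Set
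\[
m=\tn{\nabla\vp}_2,\qquad B=\sum_{j\geq0}(1+j)\tn{\nabla P_j\vp}_{4/3}.
\]
Both are finite by \eqref{eq:H2}. Since $Y$ is Gaussian, \eqref{eq:spec} gives $\tn{\nabla P_{\leq j}Y}_4\leq C(1+j)$. In $P_j(\nabla Y\cdot\nabla P_i\vp)$ we may replace $Y$ by $P_{\leq\max\{i,j\}+2}Y$. Summing over $i$,
\begin{equation}\label{eq:cross}
\tn{P_j(\nabla Y\cdot\nabla\vp)}_1\leq C(1+j)B .
\end{equation}
The case $j=0$ controls the spatial mean of $\nabla Y\cdot\nabla\vp$. So \eqref{eq:mean} and \eqref{eq:moments} yield
\begin{equation}\label{eq:balance}
\Big|\frac{\E[\bar\vp(1)-\bar\vp(T)]}{T-1}-2m^2\Big|\leq C(1+B).
\end{equation}

Write \eqref{eq:P} as $(\pa_t+\Delta^2)\vp=\mathcal R$. By \eqref{eq:moments} and \eqref{eq:cross},
\[
\tn{P_j\mathcal R}_1\leq C\big(m^2+2^jm+(1+j)B+4^j\big).
\]
For $j\geq1$ we have $\|\e^{-t\Delta^2}\nabla P_jf\|_{L^1}\leq C2^j\e^{-c16^jt}\|P_jf\|_{L^1}$. Duhamel's formula from time $1$, together with \eqref{eq:univ}, then gives
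\[
\tn{\nabla P_j\vp}_1\leq C8^{-j}\Big(\tn{P_j\mathcal R}_1+\frac{C_L}{T-1}\Big)\leq C2^{-j}(1+m^2+B)
\]
for $T\geq T_0$. The final bound is trivial for $j=0$. Interpolating with $\tn{\nabla P_j\vp}_2\leq Cm$ and summing, we get $B\leq C(1+m^2+B)^{1/2}m^{1/2}$. Hence $B\leq C(1+m^{3/2})$.

Now \eqref{eq:speed} and \eqref{eq:balance} give $m^2\leq C(1+m^{3/2})$ for $T\geq T_0$. So $m+B\leq C$, and \eqref{eq:balance} bounds the speed from both sides. As $\phi=Y+4\vp$ and $\E\bar Y=0$, the theorem follows.
\end{proof}

\subsection{Stationary solutions on the plane}

\begin{proof}[Proof of Corollary \ref{c:plane}]
Take $L_1=L_2=L$ and $\phi_0=0$, and extend all fields periodically. Their law is invariant under spatial translations. Shift them in time by an independent random variable, uniform on $[1,T_L]$ with $T_L=\max\{T_0,L\}$. Subtract a constant from $\vp$ so that its mean on the unit ball vanishes at time $0$. By Theorem \ref{t:uniform}, $\nabla\vp$ is bounded in probability in $L^2_{loc}(\R\times\R^2)$ as $L\to\infty$.

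To pass to the limit we need one more derivative. Fix a ball $B$. Let $\zeta$ be the square of a smooth cutoff that is supported in $B$ and equals $1$ on the concentric ball of half the radius. Then $|\nabla\zeta|\leq C\zeta^{1/2}$. Set
\[
\vp_*=\vp-\frac{\int\zeta^2\vp}{\int\zeta^2},\qquad w=\zeta\vp_*,\qquad b=\|\nabla\vp\|_{L^2(B)},\qquad M_B=1+\|Y\|_{L^\infty(B)}+\|F\|_{L^\infty(B)} .
\]
With constants depending only on $B$, we have $\|\vp_*\|_{L^4(B)}\leq Cb$ and $\|\Delta w-\zeta\Delta\vp\|\leq Cb$. Since $\int\zeta w=0$, also $\frac12\ddt\|w\|^2=\int\zeta w\,\pa_t\vp$.

We insert \eqref{eq:P}. The bi-Laplacian gives $\int\Delta(\zeta w)\Delta\vp\geq\frac12\|\Delta w\|^2-Cb^2$. The other linear terms and the forcing are bounded by $CM_B\big(1+b^2+(1+\|w\|)(b+\|\Delta w\|)\big)$. For the nonlinear term, we use $\zeta\nabla\vp=\nabla w-\vp_*\nabla\zeta$ and \eqref{eq:GN}:
\begin{align*}
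\Big|\int\zeta w|\nabla\vp|^2\Big|&\leq b\|w\|_{L^4}\|\nabla w\|_{L^4}+Cb\|\vp_*\|_{L^4(B)}^{1/2}\|w\|_{L^4}^{3/2}\\
&\leq Cb\|w\|\|\Delta w\|+Cb^{3/2}\|w\|^{9/8}\|\Delta w\|^{3/8}.
\end{align*}
By Young's inequality,
\[
\ddt\|w\|^2+\tfrac14\|\Delta w\|^2\leq CM_B^2(1+b^2)(1+\|w\|^2).
\]
Since $\|w\|\leq Cb$, we can start Gr\"onwall's lemma at a time when $b^2$ does not exceed its average over a unit interval. With \eqref{eq:moments} and the equation, this shows that $\vp$ is bounded in probability in $L^2_{loc}H^2_{loc}\cap H^1_{loc}H^{-2}_{loc}$. By the Aubin-Lions lemma, its laws are tight in $L^2_{loc}H^1_{loc}$.

For fixed $\eps$, the Gaussian fields $(\xi,Y_\eps,Y_\eps')$ converge in law as $L\to\infty$ to their counterparts on the plane, because their covariances are Riemann sums. So does $F_\eps$, jointly with them. The convergence in Lemma \ref{l:noise} is uniform in $L$, so $(\xi,Y,F)$ converges in law too.

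We apply Skorokhod's theorem along a subsequence, jointly to these fields, to $\vp$, and to the local norms of $\vp$. Then $Y$ and $F$ converge locally uniformly, $\nabla\vp$ converges strongly in $L^2_{loc}$, and $\Delta\vp$ converges weakly in $L^2_{loc}$. So the limit solves \eqref{eq:P}. It is stationary in time because $T_L\to\infty$. Spatial stationarity and the independence of the future noise are preserved under convergence in law. The energy bound follows from Fatou's lemma.
\end{proof}

\section{Global existence for the three-dimensional KSE with shear}\label{s:shear}

Let $H_A=\Delta^2+AU(y)\pa_x$ act on the complex $L^2(\T^3)$ functions with zero average in $x$. We need only a qualitative form of enhanced dissipation, in the spirit of \cite{CKRZ}.

\begin{lemma}\label{l:semigroup}
There are $\lambda_A\geq0$, with $\lambda_A\to\infty$ as $A\to\infty$, such that $\|\e^{-tH_A}\|_{\mathrm{op}}\leq5\,\e^{-\lambda_At}$ for all $t\geq0$.
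\end{lemma}

\begin{proof}
The operator $H_A$ is $m$-accretive. By Wei's theorem \cite[Theorem 1.3]{Wei}, $\|\e^{-tH_A}\|_{\mathrm{op}}\leq\e^{\pi/2-\lambda_At}$, where
\[
\lambda_A=\inf\{\|(H_A-i\tau)f\|:\ \tau\in\R,\ f\in D(H_A),\ \|f\|=1\}.
\]
Suppose that $A_n\to\infty$, $\|f_n\|=1$ and $\|(H_{A_n}-i\tau_n)f_n\|\leq C$. Pairing with $f_n$ and taking real parts bounds $f_n$ in $H^2$. Along a subsequence, $f_n\to f$ in $H^1$, with $\|f\|=1$.

Dividing by $A_n$ shows that $U\pa_xf_n-i(\tau_n/A_n)f_n\to0$ in $H^{-2}$. Hence $\tau_n/A_n$ is bounded, and $U\pa_xf=i\tau f$ for some $\tau\in\R$. Every Fourier coefficient of $f$ in $x$ with nonzero frequency is then supported in a level set of $U$. So $f=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3D}]
All norms are taken on $\T^3$, and no constant depends on $A$. The transport term drops out of the $L^2$ estimates, and \eqref{eq:GN} with $d=3$ gives
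\begin{equation}\label{eq:energy3}
\ddt\|\tilde\phi\|^2+\|\Delta\phi\|^2\leq C\big(1+\|\tilde\phi\|^{10}\big).
\end{equation}
The analogue of \eqref{eq:stab} also holds. As in the proof of Proposition \ref{p:path}, there is a unique local solution, which continues as long as $\|\tilde\phi\|$ is bounded.

Let $\Phi$ be the solution of the two-dimensional equation \eqref{eq:KSE} with data $\pz(0)$. Proposition \ref{p:path}, with $\bv$, $Y$ and $F$ equal to zero, provides a constant $R_*$ and an increasing function $R_1(R)\geq R$ such that
\[
\|\tilde\Phi(1)\|\leq R_*,\qquad\sup_{0\le t\le1}\|\tilde\Phi\|+\|\Delta\Phi\|_{L^2(0,1;L^2)}\leq R_1(R)\quad\text{if }\|\tilde\Phi(0)\|\leq R .
\]
We may assume that $R\geq R_*+1$, and we use only that $\|\tilde\phi(0)\|\leq R$. Let $[0,t_0]\subset[0,1]$ be the maximal interval on which
\begin{equation}\label{eq:boot}
\|\tilde\phi(t)\|\leq R_1(R)+5R+1 .
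\end{equation}
By \eqref{eq:energy3}, $\int_0^{t_0}\|\Delta\phi\|^2\leq C_R$.

The component $\pn$ satisfies
\[
\pa_t\pn+H_A\pn=\mathcal N:=-\Delta\pn-\tfrac12\big(\nabla(\phi+\pz)\cdot\nabla\pn\big)_{\neq}.
\]
Let $z=\|\pn(0)\|\leq R$. Testing with $\pn$, as for \eqref{eq:stab}, gives
\[
\sup_{[0,t_0]}\|\pn\|^2+\int_0^{t_0}\|\Delta\pn\|^2\leq C_Rz^2 .
\]
By \eqref{eq:GN}, $\|\mathcal N\|_{L^{8/7}(0,t_0;L^2)}\leq C_Rz$. Duhamel's formula, Lemma \ref{l:semigroup} and H\"older's inequality yield
\begin{equation}\label{eq:decay}
\|\pn(t)\|\leq\big(5\e^{-\lambda_At}+C_R\lambda_A^{-1/8}\big)z,\qquad0\le t\leq t_0 .
\end{equation}

The average $\pz$ solves the two-dimensional KSE with the force $f=-\frac12(|\nabla\pn|^2)_{=}$. If $\lambda_A\geq1$, then \eqref{eq:GN} and \eqref{eq:decay} give
\[
\int_0^{t_0}\|f\|\leq C\Big(\int_0^{t_0}\|\pn\|^2\Big)^{1/8}\Big(\int_0^{t_0}\|\Delta\pn\|^2\Big)^{7/8}\leq C_R\lambda_A^{-1/32}.
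\]
Estimate \eqref{eq:stab} for $w=\pz-\Phi$ holds with the additional term $2\|f\|\|w\|$. Hence $\|\pz-\Phi\|\leq C_R\lambda_A^{-1/32}$ on $[0,t_0]$.

Choose $A_0$ so that, for $A\geq A_0$, this last bound is at most $1/2$ and $5\e^{-\lambda_A}+C_R\lambda_A^{-1/8}\leq1/(3R)$. Then $\|\tilde\phi\|\leq R_1(R)+\frac12+5R+\frac13$ on $[0,t_0]$. This improves \eqref{eq:boot}, so $t_0=1$. Moreover,
\[
\sup_{[0,1]}\|\pn\|\leq6z,\qquad\|\pn(1)\|\leq\tfrac13\min\{z,1\},\qquad\|\tilde\phi(1)\|\leq R_*+1\leq R .
\]
The argument can therefore be repeated on each interval $[n,n+1]$. This gives global existence and the decay of $\pn$. For $t\geq1$ it gives $\|\tilde\phi(t)\|\leq R_1(R_*+1)+3$.
\end{proof}

\section{One-sided estimates}\label{s:onesided}

In this section we prove Proposition \ref{p:key}. We first describe the maximizer in \eqref{eq:Lambda}.

\begin{lemma}\label{l:max}
For every $V\in C^\infty(\T^2)$ there are smooth functions $h$ and $\rho>0$, with $\int\rho=1$, such that
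\begin{equation}\label{eq:EL}
V-\Delta h+\tfrac12h^2=\Lambda[V],\qquad\Delta\rho=h\rho .
\end{equation}
This $\rho$ is the maximizer in \eqref{eq:Lambda}. If $V=\Delta\vp-\tilde\vp$, then $\|\tilde\vp\|\leq C(1+\Lambda[V])$.
\end{lemma}

\begin{proof}
Let $\lambda=\inf_h\max(V-\Delta h+\frac12h^2)\geq\bar V$, the infimum being over smooth $h$. For $\mu>\lambda$, the equation
\[
-\Delta h+\tfrac12h^2=\mu-V
\]
has a smooth subsolution, and large constants are supersolutions. So it has a smooth solution $h_\mu$. Integrating the equation gives $\overline{h_\mu^2}=2(\mu-\bar V)$. Hence $\Delta h_\mu$ is bounded in $L^1$ as $\mu\downarrow\lambda$. In two dimensions this bounds $h_\mu$ in every $L^q$, $q<\infty$, and then in every $C^k$ by elliptic regularity. A subsequence converges to a solution $h$ with $\mu=\lambda$.

Let $\rho>0$ be the principal eigenfunction of $-\Delta+h$, with $\int\rho=1$ and eigenvalue $\kappa$. For $s\in\R$,
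\[
V-\Delta(h+s\rho)+\tfrac12(h+s\rho)^2=\lambda+s\kappa\rho+\tfrac12s^2\rho^2 .
\]
If $\kappa\neq0$, the right-hand side is everywhere less than $\lambda$ for a suitable small $s$, which contradicts the definition of $\lambda$. So $\kappa=0$. For any admissible density $\varrho$,
\[
\int\varrho V-\frac12\int\frac{(\Delta\varrho)^2}{\varrho}=\lambda-\frac12\int\varrho\Big(h-\frac{\Delta\varrho}{\varrho}\Big)^2 .
\]
Thus $\Lambda[V]=\lambda$, with equality exactly at $\varrho=\rho$.

Finally, let $V=\Delta\vp-\tilde\vp$. Then $\overline{h^2}=2\Lambda$ and $(\Delta-1)(\tilde\vp-h)=\Lambda+h-\frac12h^2$. The right-hand side has $L^1$ norm at most $C(1+\Lambda)$. Since $L^1(\T^2)\subset H^{-2}(\T^2)$, the last claim follows.
\end{proof}

From now on, all constants are absolute. Fix a time, take $V=\Delta\vp-\vp-\chi$, and set
\[
g=\vp-h,\qquad p=\nabla\log\rho,\qquad\av{f}=\int\rho f,\qquad\|f\|_q=\av{|f|^q}^{1/q}.
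\]
By \eqref{eq:EL},
\begin{equation}\label{eq:g}
\Delta g=\Lambda+\vp+\chi-\tfrac12h^2,\qquad\nabla\Delta g=\nabla\vp+\nabla\chi-h\nabla h,\qquad\dv p=h-|p|^2 .
\end{equation}
For every smooth function $f$ and every $C^1$ vector field $X$,
\begin{equation}\label{eq:ibp}
\av{\Delta f}=\av{hf},\qquad\av{\dv X+p\cdot X}=0 .
\end{equation}
We also define
\begin{equation}\label{eq:Theta}
\Theta=2|D^2h|^2-(\Delta h)^2=(\pa_1^2h-\pa_2^2h)^2+4(\pa_1\pa_2h)^2\geq0,
\end{equation}
and
\[
\mathcal E=\av{\Theta+4|D^2g|^2+2|\nabla g|^2}.
\]

The next identity is the heart of the proof. The bi-Laplacian and the nonlinearity each produce a cubic term without a sign, and the two terms cancel.

\begin{lemma}\label{l:identity}
We have
\[
\av{(h-1)\big(\Delta^2\vp+2|\nabla\vp|^2\big)}=\mathcal E+\av{h\Delta\chi+4\nabla g\cdot\nabla\chi-2|\nabla h|^2}.
\]
\end{lemma}

\begin{proof}
A direct computation gives $\Delta(h\Delta h-|\nabla h|^2)=h\Delta^2h-\Theta$. By \eqref{eq:ibp},
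\[
\av{h\Delta^2h}=\av{\Theta+h^2\Delta h-h|\nabla h|^2}.
\]
By \eqref{eq:g}, $\Delta^2g=\Delta\vp+\Delta\chi-h\Delta h-|\nabla h|^2$. Since $\av{\Delta^2\vp}=\av{h\Delta\vp}$, it follows that
\begin{equation}\label{eq:visc}
\av{(h-1)\Delta^2\vp}=\av{\Theta-2h|\nabla h|^2+h\Delta\chi}.
\end{equation}
Next, \eqref{eq:ibp}, Bochner's formula and \eqref{eq:g} give
\[
\av{h|\nabla g|^2}=\av{\Delta|\nabla g|^2}=\av{2|D^2g|^2+2\nabla g\cdot(\nabla\vp+\nabla\chi-h\nabla h)}.
\]
We expand $h|\nabla\vp|^2=h|\nabla g|^2+2h\nabla g\cdot\nabla h+h|\nabla h|^2$ and use $2\nabla g\cdot\nabla\vp-|\nabla\vp|^2=|\nabla g|^2-|\nabla h|^2$. The result is
\begin{equation}\label{eq:inv}
\av{(h-1)|\nabla\vp|^2}=\av{h|\nabla h|^2+2|D^2g|^2+|\nabla g|^2-|\nabla h|^2+2\nabla g\cdot\nabla\chi}.
\end{equation}
Adding \eqref{eq:visc} and twice \eqref{eq:inv} proves the lemma.
\end{proof}

On its face, $\mathcal E$ controls only the trace-free part of $D^2h$. To absorb the rough coefficients we need much more.

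\begin{lemma}\label{l:coercive}
Let $Q=1+|D^2g|^2+|\nabla g|^2+|D^2h|^2+|\nabla h|^{8/3}+h^4+|p|^8$. Then
\[
\av{Q}\leq C\big(1+\mathcal E+\av{|\nabla\chi|^2}\big).
\]
\end{lemma}

\begin{proof}
Write $E^2=1+\mathcal E+\av{|\nabla\chi|^2}$, $a=\|D^2h\|_2$ and $m=\|h\|_4^2$. Each step applies the second identity in \eqref{eq:ibp} to suitable vector fields.

\emph{Step 1: the bound on $p$.} This is an integrated form of the Cheng-Yau gradient estimate \cite{CY}. Let $r=|p|^2$ and $G=\nabla p$, so that $\tr G=h-r$. The fields $r^3p$ and $r^2(Gp-(\tr G)p)$ give
\begin{gather*}
\av{hr^3+6r^2\,p\cdot Gp}=0,\\
\av{r^2|G|^2+4r|Gp|^2}=\av{h^2r^2-hr^3-5r^2\,p\cdot Gp+4hr\,p\cdot Gp}.
\end{gather*}
We substitute the first identity into the second and use $4hr\,p\cdot Gp\leq4r|Gp|^2+h^2r^2$. This gives $\av{r^2|G|^2}\leq\av{2h^2r^2+\frac16|h|r^3}$. On the other hand, $|G|^2\geq\frac12(h-r)^2\geq\frac12r^2-|h|r$. Hence $\av{r^4}\leq\av{4h^2r^2+\frac73|h|r^3}$, and H\"older's inequality yields
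\begin{equation}\label{eq:pbound}
\|p\|_8\leq Cm^{1/4}.
\end{equation}

\emph{Step 2: the bound on $\nabla h$.} The field $h|\nabla h|^{2/3}\nabla h$ gives
\[
\av{|\nabla h|^{8/3}}\leq C\av{|h||\nabla h|^{2/3}\big(|D^2h|+|p||\nabla h|\big)}\leq Cm^{1/2}\|\nabla h\|_{8/3}^{2/3}\big(a+\|p\|_8\|\nabla h\|_{8/3}\big).
\]
With \eqref{eq:pbound} and Young's inequality, we obtain
\begin{equation}\label{eq:gradh}
\|\nabla h\|_{8/3}^2\leq Cm^{1/2}(a+m),\qquad\big\||p||\nabla h|\big\|_2^2\leq Cm(a+m).
\end{equation}

\emph{Step 3: the bound on $D^2h$.} The field $\Delta h\,\nabla h-D^2h\,\nabla h$ has divergence $(\Delta h)^2-|D^2h|^2=|D^2h|^2-\Theta$. By \eqref{eq:gradh}, $a^2\leq\av{\Theta}+Ca\,m^{1/2}(a+m)^{1/2}$. Therefore
\begin{equation}\label{eq:hess}
a\leq C(E+m).
\end{equation}

\emph{Step 4: the bound on $h$.} The fields $h^3p$ and $h\,\Delta g\,p$ give
\[
\av{h^4+3h^2\,p\cdot\nabla h}=0,\qquad\av{\Delta g\,(p\cdot\nabla h+h^2)+h\,p\cdot\nabla\Delta g}=0 .
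\]
Inserting $\nabla\Delta g$ from \eqref{eq:g}, we find
\[
\tfrac13\av{h^4}=-\av{\Delta g\,(p\cdot\nabla h+h^2)}-\av{h\,p\cdot(\nabla g+\nabla h+\nabla\chi)}.
\]
By \eqref{eq:pbound}--\eqref{eq:hess}, and since $E\geq1$,
\[
m^2\leq CE(E+m)+Cm^{3/4}\big(E+(E+m)^{3/4}\big)\leq CE(E+m)+C(E+m)^{3/2}.
\]
Hence $m\leq CE$. Going back to \eqref{eq:pbound}--\eqref{eq:hess} gives $\av{Q}\leq CE^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
Since $|\Lambda[V_1]-\Lambda[V_2]|\leq\|V_1-V_2\|_{L^\infty}$, the function $\Lambda(t)$ is locally Lipschitz. Let $t$ be a point of differentiability. Using $\rho(t)$ in \eqref{eq:Lambda} at nearby times gives a smooth lower bound for $\Lambda$, with equality at $t$. Therefore
\[
\frac{\dd\Lambda}{\dd t}=\av{\pa_t(\Delta\vp-\vp-\chi)}=\av{(h-1)\pa_t\vp}-\av{\pa_t\chi}.
\]
By \eqref{eq:P} and Lemma \ref{l:identity},
\begin{align*}
\frac{\dd\Lambda}{\dd t}+\mathcal E+\av{\pa_t\chi}={}&\av{2|\nabla h|^2-4\nabla g\cdot\nabla\chi-(h-1)(\Delta\vp+\bv\cdot\nabla\vp)}\\
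&-\av{h\Delta\chi}-\av{(h-1)\nabla Y\cdot\nabla\vp}+\av{(h-1)(1-\Delta)F}.
\end{align*}
In the last three terms we move the derivatives away from $\chi$, $Y$ and $F$:
\begin{align*}
-\av{h\Delta\chi}&=\av{(\nabla h+hp)\cdot\nabla\chi},\\
-\av{(h-1)\nabla Y\cdot\nabla\vp}&=\av{Y\big[(\nabla h+(h-1)p)\cdot\nabla\vp+(h-1)\Delta\vp\big]},\\
\av{(h-1)(1-\Delta)F}&=-\av{F\big[\Delta h+2p\cdot\nabla h+(h-1)^2\big]}.
\end{align*}
Pointwise,
\[
|p|\leq Q^{1/8},\qquad1+|h|\leq2Q^{1/4},\qquad|\nabla h|\leq Q^{3/8},\qquad|\nabla\vp|+|\Delta\vp|+|\Delta h|\leq CQ^{1/2}.
\]
So every integrand on the right-hand side is at most $CKQ^{7/8}$, where $K=1+|\bv|+|Y|+|F|+|\nabla\chi|$. Lemma \ref{l:coercive} gives $\mathcal E\geq c\av{Q}-\av{K^2}$. By Young's inequality,
\[
\frac{\dd\Lambda}{\dd t}+\frac c2\av{Q}\leq\av{C_0K^8-\pa_t\chi}.
\]
Finally, $\Lambda+\vp+\chi=\Delta g+\frac12h^2$ by \eqref{eq:g}, so $\mathcal D\leq C\av{Q}$. This proves \eqref{eq:key}.
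\end{proof}

\begin{remark}\label{r:dim}
The algebra of Lemma \ref{l:identity} is valid in every dimension, with $\Theta=2|D^2h|^2-(\Delta h)^2$. The sign of $\Theta$ in \eqref{eq:Theta}, however, holds only for $d\leq2$. For $d=3$, $\Theta$ is negative wherever $D^2h$ is close to a nonzero multiple of the identity. We do not know whether $\mathcal E$ remains coercive in that case. This is why Theorem \ref{t:3D} needs the shear.
\end{remark}

\end{document}
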